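\documentclass[reqno]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\sfe}{SFE}

\begin{document}

\title[Gibbs states of random surfaces with hard-core constraints]{Gibbs states and local statistics of two-dimensional random surfaces with hard-core constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider real-valued random surfaces on $\Z^2$ with a convex potential having a hard core. The basic example is the hammock potential, which gives a uniformly chosen Lipschitz function. We prove that their local statistics are universal: every boundary condition within $o(n)$ of a plane of non-extremal slope $u$ produces, at the center of a box of radius $n$, the translation-invariant gradient Gibbs measure $\mu_u$. Thus the local statistics converge at every liquid point of every limit shape, as Cohn, Kenyon and Propp conjectured for tilings. We deduce a theorem of Aizenman--Higuchi type: an extremal gradient Gibbs measure is one of the $\mu_u$ if and only if it is delocalized, and if and only if its macroscopic slopes stay away from the hard core. The slope condition cannot be dropped. From four GUE corners processes we build a localized Gibbs measure for the hammock potential, so the Mermin--Wagner theorem, as a statement about all Gibbs states, fails under hard-core constraints.
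\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the microscopic appearance of a two-dimensional random surface under general boundary conditions. Throughout, the potential $U:\R\to[0,\infty]$ satisfies
\begin{equation}\label{eq:U}
U\text{ is even and convex},\quad U(0)=0,\quad U\in C^2((-1,1)),\quad U(s)=\infty\text{ for }|s|\ge1.
\end{equation}
The \emph{hammock potential} of Brascamp, Lieb and Lebowitz \cite{BLL} is the one vanishing on $(-1,1)$. For an oriented edge $e=(x,y)$ write $\nabla_e\ph:=\ph_y-\ph_x$, and call $\ph$ \emph{Lipschitz} if $|\nabla_e\ph|<1$ for all $e$. Given a finite $\Lambda\subset\Z^2$ and a function $\tau$ on its outer vertex boundary $\partial\Lambda$, define
\begin{equation}\label{eq:mu}
d\mu_\Lambda^\tau(\ph):=\frac1{Z_\Lambda^\tau}\exp\Big(-\sum_{e\cap\Lambda\ne\emptyset}U(\nabla_e\ph)\Big)\prod_{x\in\Lambda}d\ph_x,\qquad\ph=\tau\text{ on }\partial\Lambda.
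\end{equation}
We call $\tau$ \emph{admissible} if $Z_\Lambda^\tau>0$. A \emph{Gibbs measure} is a probability measure on Lipschitz functions on $\Z^2$ whose conditional laws in finite sets are given by \eqref{eq:mu}. A \emph{gradient Gibbs measure} is defined in the same way for functions modulo additive constants. It is \emph{localized} if it is the projection of a Gibbs measure, and \emph{delocalized} otherwise.

Sheffield \cite{She} proved that for each slope $u\in(-1,1)^2$ exactly one ergodic gradient measure minimizes the specific free energy among translation-invariant measures of slope $u$. This measure, denoted $\mu_u$, is an extremal gradient Gibbs measure. On the macroscopic scale the surface follows a limit shape; see Lammers and Tassy \cite{LT}. If the limit shape has slope $u$ at some point, does the surface look like $\mu_u$ there? Are there other states, without translation invariance?

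For domino tilings a positive answer to the first question was conjectured by Cohn, Kenyon and Propp \cite{CKP}, and for lozenge tilings it was proved by Aggarwal \cite{Agg} with the help of exact solvability. The model for the second question is the theorem of Aizenman \cite{Aiz80} and Higuchi \cite{Hig} on the planar Ising model. Free energy estimates do not settle either question, as they describe only spatial averages and allow a sparse set of exceptional vertices. When $U''$ is bounded away from zero and infinity, one can compare boundary conditions through the Langevin dynamics, as in Funaki and Spohn \cite{FS}, Miller \cite{Mil} and Armstrong and Dario \cite{AD}. The hammock potential violates both bounds.

We answer both questions for the potentials \eqref{eq:U}. Let $Q_r(x):=\{y\in\Z^2:\|y-x\|_\infty\le r\}$ and $Q_r:=Q_r(0)$.

\begin{thm}\label{thm:main}
Let $u\in(-1,1)^2$, $k\ge1$ and $\delta>0$. There exist $\eps>0$ and $n_0$ with the following property. If $n\ge n_0$ and $\tau$ is an admissible boundary condition with
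\[
|\tau_x-u\cdot x|\le\eps n\quad\text{for all }x\in\partial Q_n,
\]
then the laws of $(\ph_x-\ph_0)_{x\in Q_k}$ under $\mu_{Q_n}^\tau$ and under $\mu_u$ are within $\delta$ in total variation.
\end{thm}

Nothing is assumed about $\tau$ on scales below $\eps n$. For this reason the theorem applies inside any limit shape.

\begin{cor}\label{cor:shape}
Let $\ph^n$ be sampled from $\mu_{\Lambda_n}^{\tau_n}$, let $\Omega\subseteq\R^2$ be open and let $f:\Omega\to\R$ be continuous. Suppose that for every compact $K\subset\Omega$ we have $nK\cap\Z^2\subseteq\Lambda_n$ for large $n$, and $\max_{x\in nK\cap\Z^2}|\ph^n_x/n-f(x/n)|\to0$ in probability. Call $z\in\Omega$ \emph{liquid} if $f$ is differentiable at $z$ and $\nabla f(z)\in(-1,1)^2$. Then the set of liquid points is open. If $z$ is liquid and $x_n/n\to z$, then the gradient of $\ph^n(x_n+\cdot)$ converges to $\mu_{\nabla f(z)}$, in total variation on every finite box.
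\end{cor}

In the next theorem neither translation invariance nor the existence of a slope is assumed.

\begin{thm}\label{thm:class}
For an extremal gradient Gibbs measure $\mu$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\mu=\mu_u$ for some $u\in(-1,1)^2$.
\item[(b)] $\mu$ is delocalized.
\item[(c)] With positive probability there is a $\kappa>0$ such that
\[
|\ph_x-\ph_y|\le(1-\kappa)\|x-y\|_1+o(\|x\|_1+\|y\|_1)\quad\text{as }\|x\|_1+\|y\|_1\to\infty.
\]
\end{enumerate}
\end{thm}

One might expect (b) to hold always. Indeed, for smooth interactions Dobrushin and Shlosman \cite{DS75,DS80} showed that two-dimensional Gibbs measures preserve compact continuous symmetries and, under suitable bounds on the potential, do not exist for random surfaces. Ioffe, Shlosman and Velenik \cite{ISV} weakened the smoothness assumptions. With a hard core both statements are false.

\begin{thm}\label{thm:exotic}
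The hammock potential on $\Z^2$ has a Gibbs measure. Moreover, for every $0<\gamma\le\pi/2$, the model of uniformly chosen spins $S:\Z^2\to\mathbb S^1$, constrained so that adjacent spins make an angle smaller than $\gamma$, has a Gibbs measure which is not invariant under rotations of the spins.
\end{thm}

All constraints here are strict inequalities, so these measures are not frozen: their finite-dimensional marginals have densities.

Mermin--Wagner arguments for hard-core interactions originate with Richthammer \cite{Ric}. Mi\l o\'s and Peled \cite{MP} adapted his method to random surfaces and proved logarithmic delocalization on the torus, without convexity. Their use of reflection positivity restricts them to the untilted torus, and they asked about other boundary conditions and about Gibbs states. Cohen-Alloro and Peled \cite{CP} replaced reflection positivity for monotone potentials with zero boundary values. A recent preprint \cite{OAI} obtains Gaussian free field and $\mathrm{SLE}_4$ limits for the hammock potential on the triangular lattice. Those results concern fluctuations and are not used here. Our theorems require convexity and, apart from Theorem~\ref{thm:dich}, are limited to real heights in two dimensions.

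\subsection{Overview of the proof}

\subsubsection{Delocalization implies translation invariance}
Translating a Lipschitz function by one lattice step changes its values by less than $1$. We show that the effect of \emph{any} bounded change of the boundary condition on the gradients near the origin is at most a constant times the largest probability that $\ph_0$ lies in a unit interval. The reason is that, for ordered boundary conditions, the total variation distance is attained on an increasing event. It therefore suffices to prove delocalization for all nearly planar boundary conditions, and to identify the slope at the origin.

\subsubsection{Keeping the surface away from the hard core}
As in \cite{MP}, delocalization follows once the nearly saturated edges form small clusters. Log-concavity reduces this to a mild estimate on single edges. The estimate is needed at every edge, however, and Theorem~\ref{thm:exotic} shows that it depends on the boundary condition. We prove it by showing that a surface which is nearly planar on one scale is more so on the next smaller scale, down to scales of order one. The iteration follows the scheme of Avellaneda and Lin \cite{AL} and Savin \cite{Sav}. It rests on two facts: the mean of the surface almost minimizes a convex energy, with a polynomially small error, and the surface tension is uniformly elliptic on compact sets of slopes. The same iteration identifies the slope.

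\subsubsection{Reader's guide}
Section~\ref{sec:bounded} treats bounded changes of the boundary condition. Section~\ref{sec:extremal} contains the estimate on nearly saturated edges and the Mermin--Wagner argument. Section~\ref{sec:tension} studies the surface tension and Section~\ref{sec:reg} carries out the iteration. Theorems~\ref{thm:main} and~\ref{thm:class} and Corollary~\ref{cor:shape} are proved in Section~\ref{sec:proofs}. Section~\ref{sec:exotic}, which can be read on its own, proves Theorem~\ref{thm:exotic}. Open questions are collected in Section~\ref{sec:open}.

We write $K_\kappa:=[-1+\kappa,1-\kappa]^2$, $B_r:=[-r,r]^2$, $\ell_u(x):=u\cdot x$ and $|u|:=\|u\|_\infty$. Constants $C,c>0$ may change from line to line and depend only on $U$ and $\kappa$ unless stated otherwise.

\section{Bounded changes of the boundary condition}\label{sec:bounded}

In this section only, we work on $\Z^d$ for any $d\ge1$ and allow two settings. Either the heights are real, $U$ satisfies \eqref{eq:U} and $M:=1$. Or the heights are integers, $U$ is even, convex and finite exactly on $\{-M,\dots,M\}$, and Lipschitz means $|\nabla_e\ph|\le M$.

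By convexity the Hamiltonian is submodular, that is, $H(\ph\wedge\psi)+H(\ph\vee\psi)\le H(\ph)+H(\psi)$. The four functions theorem \cite{KR} has two standard consequences. First, if some variables of $e^{-H}$ are integrated out, then minus the logarithm of the result is submodular in the remaining variables, boundary values included. Second, $\mu_\Lambda^\tau$ is stochastically increasing in $\tau$. Set
\[
q_n(\tau):=\sup_{a\in\R}\mu_{Q_n}^\tau(a\le\ph_0\le a+1).
\]

\begin{lem}\label{lem:sandwich}
Let $k\le n$ and let $\tau,\tau'$ be admissible on $\partial Q_n$ with $|\tau-\tau'|\le M$. The laws of $(\ph_x-\ph_0)_{x\in Q_k}$ under $\mu_{Q_n}^\tau$ and $\mu_{Q_n}^{\tau'}$ are within $2M(dk+1)\,q_n(\tau)$ in total variation.
\end{lem}

\begin{proof}
Replacing $\tau$ by $\tau-M$, we may assume $\tau\le\tau'\le\tau+2M$. Let $\nu,\nu'$ be the two laws of $\ph|_{Q_k}$, with densities $f,f'$. Submodularity gives
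\[
f(\xi')f'(\xi)\le f(\xi)f'(\xi')\quad\text{whenever }\xi\le\xi'.
\]
So if $f'(\xi)>f(\xi)$ and $\xi'\ge\xi$, then $f'(\xi')\ge f(\xi')$. Thus $f'\ge f$ on the increasing set $A$ generated by $\{f'>f\}$. The total variation distance between $\nu$ and $\nu'$ is therefore $\nu'(A)-\nu(A)$. By stochastic monotonicity $\nu'(A)\le\nu(A-2M)$, so the distance is at most $\nu((A-2M)\setminus A)$.

Let $\xi,\xi'$ be Lipschitz functions in $(A-2M)\setminus A$. As $\xi+2M\in A$ and $\xi'\notin A$, some $x\in Q_k$ has $\xi'_x<\xi_x+2M$. Hence $\xi'_0<\xi_0+2M(dk+1)$. So on this set the height at the origin is confined to an interval of length $2M(dk+1)$.
\end{proof}

We use two general facts. If $\mu$ is an extremal gradient Gibbs measure, then for $\mu$-almost every $\ph$ the gradient marginals of $\mu_{Q_n}^\ph$ converge weakly to $\mu$ (see \cite[Chapter 7]{Geo} and \cite[Chapter 3]{She}). Also, by dominated convergence, the law on $\Lambda$ of $\mu_\Lambda^\ph$ depends continuously on $\ph$, in total variation, at every Lipschitz $\ph$.

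\begin{thm}\label{thm:dich}
In either setting and in every dimension, a delocalized extremal gradient Gibbs measure $\mu$ is translation invariant.
\end{thm}

\begin{proof}
Let $\ph$ be sampled from $\mu$ and let $z$ be a unit lattice vector. The gradient laws of $\ph$ and $\ph(z+\cdot)$ in $Q_k$ are the averages of those of $\mu_{Q_n}^\ph$ and $\mu_{Q_n}^{\ph(z+\cdot)}$. By Lemma~\ref{lem:sandwich} it suffices to show that $\E q_n(\ph)\to0$.

Otherwise there are a function $\ph$, a sequence $n_j\to\infty$ and constants $a_j$ such that the measures $\rho_j:=\mu_{Q_{n_j}}^{\ph-a_j}$ have gradient marginals converging to $\mu$ and satisfy $\inf_j\rho_j(|\xi_0|\le1)>0$. Encode a configuration $\xi$ by $(\xi_0,\nabla\xi)$, a point of the locally compact space $\R\times[-M,M]^{\text{edges}}$, and let $\rho\ne0$ be a vague limit point of $(\rho_j)$. Its gradient marginal is at most $\mu$, so $\rho$ is carried by Lipschitz functions.

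Let $F$ be continuous, local and compactly supported. The function $\xi\mapsto\mu_\Lambda^\xi(F)$ is bounded, vanishes for large $|\xi_0|$ and is continuous $\rho$-almost everywhere. So the identity $\rho_j(F)=\int\mu_\Lambda^\xi(F)\,d\rho_j(\xi)$ passes to the limit, and a multiple of $\rho$ is a Gibbs measure. Its gradient marginal is a gradient Gibbs measure bounded by a multiple of $\mu$, and so equals $\mu$ by extremality. This contradicts delocalization.
\end{proof}

\section{Extremal edges and the addition map}\label{sec:extremal}

We return to real heights in two dimensions. Besides \eqref{eq:mu} we use the tilted torus. For $u\in(-1,1)^2$ and an oriented edge $e$, let $u_e$ be the component of $u$ in the direction of $e$. The tilted torus measure is the measure on functions on $(\Z/L\Z)^2$, modulo constants, with partition function
\[
Z_L(u):=\int\exp\Big(-\sum_eU(\nabla_e\ph+u_e)\Big)\prod_{x\ne0}d\ph_x,\qquad\ph_0=0.
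\]
In this section $\P$ is either this measure or \eqref{eq:mu}, and $Z$ is its partition function. We put $\eta_e:=\nabla_e\ph+u_e$ in the first case and $\eta_e:=\nabla_e\ph$ in the second. Both measures are log-concave. We use freely Pr\'ekopa's theorem that marginals of log-concave functions are log-concave.

An edge is \emph{$\lambda$-extremal} if $|\eta_e|\ge1-\lambda$. A vertex of the torus or of $\Lambda$ is \emph{$\kappa$-loose} if
\[
\P(\eta_e\le1-\kappa)\ge\kappa\quad\text{for both orientations of each edge $e$ incident to it.}
\]
On the torus $\E\eta_e=u_e$. So by Markov's inequality all its vertices are $\kappa/4$-loose when $u\in K_\kappa$.

\subsection{A substitute for the chessboard estimate}

\begin{lem}\label{lem:loosen}
Let $Y$ be a set of $\kappa$-loose vertices. For every event $A$,
\begin{equation}\label{eq:loosen}
\P(A)\le C^{|Y|}\sup_\ph\mathrm{Leb}\{a\in[-\tfrac12,\tfrac12]^Y:\ph+a\in A\}.
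\end{equation}
Consequently, if $F$ is a set of edges with $\kappa$-loose endpoints and $\lambda>0$, then
\begin{equation}\label{eq:rare}
\P(\text{all edges of $F$ are $\lambda$-extremal})\le(C\lambda)^{|F|/7}.
\end{equation}
\end{lem}

\begin{proof}
Assign a real number $b_e$ to each oriented edge $e$ incident to $Y$, and write $\bar e$ for the reversed edge. Let $H^b$ and $Z(b)$ be the Hamiltonian and partition function obtained by replacing $U(\eta_e)$ with
\[
U(\max\{\eta_e-b_e,\,-\eta_e-b_{\bar e},\,0\})
\]
on these edges. As $H^b$ is jointly convex in $(\ph,b)$, the function $\log Z(b)$ is concave. It is finite near $0$, so there is a vector $p$ with $\log Z(b)\le\log Z+p\cdot b$ for all $b$.

Take $b_e=-\kappa/2$ for one $e$ and zero otherwise. On the event $\eta_e\le1-\kappa$ the energy rises by at most $U(1-\kappa/2)$. Hence $Z(b)\ge\kappa e^{-U(1-\kappa/2)}Z$, which forces $p_e\le C$. Taking now $b\equiv1$ gives $Z(1)\le C^{|Y|}Z$. For $a\in[-\frac12,\frac12]^Y$ we have $H^1(\ph)\le H^0(\ph+a)$, so
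\[
Z\,\P(A)=\int1_A(\ph+a)e^{-H^0(\ph+a)}d\ph\le\int1_A(\ph+a)e^{-H^1(\ph)}d\ph.
\]
Integrating over $a$ proves \eqref{eq:loosen}.

For \eqref{eq:rare}, choose at least $|F|/7$ vertex-disjoint edges of $F$ and let $Y$ contain one endpoint of each. The condition $1-\lambda\le|\eta_e|<1$ on each chosen edge confines one coordinate of $a$ to a set of length $2\lambda$.
\end{proof}

\subsection{The addition map}
The next lemma is a simplified form of the addition algorithm of \cite{Ric,MP}. We only need to add slowly varying functions, and for these the algorithm can be replaced by a formula.

\begin{lem}\label{lem:add}
Let $R\ge C$ be an integer and let $\zeta:\Z^2\to\R$ satisfy $|\nabla\zeta|\le R^{-4}$. On the torus, assume that $\zeta$ is linear and $L\ge R^4$. Let $\omega_x$ be the maximum of $|\nabla\zeta|$ over the edges of $Q_{R+1}(x)$ and let $S:=\{x:\omega_x>0\}$. Suppose that all vertices within $\ell^\infty$-distance $2R$ of $S$ are $\kappa$-loose. Then there are an event $\mathcal E$ and a random variable $\Xi\ge0$ with
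\[
\P(\mathcal E^c)\le C|S|e^{-R/2},\qquad\E\,\Xi\le C\sum_x\omega_x^2,
\]
such that, for every event $A$ determined by the heights outside $S$,
\[
\sqrt{Z_+(A)Z_-(A)}\ge Z\,\E\big[1_{A\cap\mathcal E}\,e^{-\Xi}\big],\quad\text{where }Z_\pm(A):=\int_A\exp\Big(-\sum_eU(\eta_e\pm\nabla_e\zeta)\Big)d\ph.
\]
\end{lem}

\begin{proof}
For $x\in S$ let $\mathcal C_s(x)$ be the component of $x$ in the graph of $s$-extremal edges of $Q_R(x)$. There are at most $C^j$ trees with $j$ edges containing $x$. So by \eqref{eq:rare} we may fix a small $\lambda=\lambda(U,\kappa)$ for which $N_x:=|\mathcal C_\lambda(x)|$ satisfies $\P(N_x>j)\le e^{-j}$ for all integers $j\ge 0$. Let $\mathcal E$ be the event that $N_x\le R/2$ for all $x\in S$. Define
\[
X_x(\ph):=\frac2\lambda\int_{\lambda/2}^\lambda\min_{\mathcal C_s(x)}\zeta\;ds\quad(x\in S),\qquad X_x:=\zeta_x\quad(x\notin S),\qquad W:=X-\zeta.
\]
On the torus $W_x$ is computed in a lift of $Q_R(x)$.

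The integrand is monotone in $s$. After one height is changed by $h$, its new value at $s$ lies between its old values at $s\pm|h|$. Hence $W_x$ is $CR\omega_x$-Lipschitz in each height of $Q_R(x)$, and almost everywhere
\[
|\partial W_x/\partial\ph_y|\le CN_x\omega_x1_{\{y\in\mathcal C_\lambda(x)\}}.
\]
So the derivative $DW$ has operator norm at most $C/R\le1/2$, and $T^\pm(\ph):=\ph\pm W(\ph)$ are bi-Lipschitz bijections which preserve $A$. Their Jacobians satisfy
\[
J^+J^-=\det(I-(DW)^2)\ge\exp(-2\|DW\|_{\mathrm{HS}}^2)\ge\exp\Big(-C\sum_{x\in S}N_x^3\omega_x^2\Big).
\]

Note that $\eta_e(T^\pm\ph)\pm\nabla_e\zeta=\eta_e(\ph)\pm\nabla_eX$. Suppose that $\mathcal E$ occurs and let $e=(x,y)$. If $x,y\notin S$ then $\nabla_eX=0$. Otherwise, if $e$ is $\lambda/2$-extremal, then $x$ and $y$ have the same clusters for all $s\in[\lambda/2,\lambda]$, and again $\nabla_eX=0$. In the remaining case $|\eta_e|<1-\lambda/2$ and $|\nabla_eX|\le N_x\omega_x+N_y\omega_y\le\lambda/4$, where terms outside $S$ are read as zero. In all cases, Taylor's theorem gives
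\[
U(\eta_e+\nabla_eX)+U(\eta_e-\nabla_eX)\le2U(\eta_e)+C(\nabla_eX)^2.
\]
Change variables by $T^\pm$ in $Z_\pm(A)$ and apply the Cauchy--Schwarz inequality. This proves the lemma with $\Xi:=C\sum_{x\in S}N_x^3\omega_x^2$.
\end{proof}

\begin{cor}\label{cor:MW}
If all vertices of $Q_{n/2}$ are $\kappa$-loose under $\mu_{Q_n}^\tau$, then $q_n(\tau)\le C(\log n)^{-1/3}$.
\end{cor}

\begin{proof}
We follow the small ball argument of \cite{MP}. Let $n$ be large, $J:=\lfloor(\log n)^{1/3}\rfloor$ and $1\le j\le J$. Let $\zeta$ equal $2j$ on $Q_{\sqrt n}$, vanish outside $Q_{n/8}$, and be affine in $\log\|x\|_\infty$ in between. With $R:=\lfloor n^{1/8}\rfloor$ we have $0\notin S$ and $\sum\omega_x^2\le CJ^2/\log n$. For a unit interval $I$, Lemma~\ref{lem:add} with $A=\{\ph_0\in I\}$ gives
\[
\tfrac12\P(\ph_0\in I+2j)+\tfrac12\P(\ph_0\in I-2j)\ge\P(\ph_0\in I)-CJ^2/\log n.
\]
The intervals $I\pm2j$ are disjoint. Summing over $j$ yields $\P(\ph_0\in I)\le1/J+CJ^2/\log n$.
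\end{proof}

\section{The surface tension}\label{sec:tension}

\subsection{The free energy of a cell}
We use the following property of log-concave measures \cite{Fra,BM}. If $X\in\R^N$ has density proportional to $e^{-V}$ with $V$ convex, then
\begin{equation}\label{eq:F}
V(\E X)\le\E V(X)\le\inf V+N.
\end{equation}

For an integer $t\ge3$, the \emph{cell} is $\Box_t:=\{0,\dots,t\}^2$. Its \emph{interior} is $\Box_t^\circ:=\{1,\dots,t-1\}^2$, and its \emph{ring} is the cycle formed by the other $4t$ vertices. For a function $\xi$ on the ring let
\[
G_t(\xi):=-\log Z_{\Box_t^\circ}^\xi+\frac12\sum_{e\subset\text{ring}}U(\nabla_e\xi).
\]
This function is convex, submodular and unchanged by adding constants, and $G_t\ge-t^2\log2$. By integrating over a small cube of configurations we also have
\begin{equation}\label{eq:Gbound}
G_t(\xi)\le Ct^2\quad\text{if $\xi$ extends to $\Box_t$ with }|\nabla\xi|\le1-\kappa.
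\end{equation}

\begin{lem}\label{lem:sigma}
The limit $\sigma(u):=-\lim_{L\to\infty}L^{-2}\log Z_L(u)$ exists for $u\in(-1,1)^2$. If $u\in K_\kappa$ and $\xi-\ell_u$ is within $\beta\le\kappa/8$ of a constant on the ring, then
\begin{equation}\label{eq:affine}
|t^{-2}G_t(\xi)-\sigma(u)|\le C(t^{-1}+\beta).
\end{equation}
\end{lem}

\begin{proof}
Let $t$ divide $L$. Tile the torus by cells and let $\Sigma$ be the union of their rings, so that $|\Sigma|\le2L^2/t$. Normalize $\ph_0=0$. The restriction of $\ph$ to $\Sigma\setminus\{0\}$ has mean zero and a log-concave density $f$. This density is continuous at $0$, with
\[
f(0)=\exp\big(-(L/t)^2G_t(\ell_u)\big)/Z_L(u).
\]
By \eqref{eq:loosen}, $f(0)\le C^{|\Sigma|}$. Since $\Sigma$ is connected, the support of $f$ has volume at most $2^{|\Sigma|}$. So \eqref{eq:F} gives $f(0)\ge e^{-|\Sigma|}\sup f\ge(2e)^{-|\Sigma|}$. Therefore
\[
|t^{-2}G_t(\ell_u)+L^{-2}\log Z_L(u)|\le C/t.
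\]
Comparing two values of $t$ through a common multiple shows that $t^{-2}G_t(\ell_u)$ converges at rate $C/t$. Taking $L=t$ identifies the limit as $\sigma(u)$. Finally, $G_t$ is convex and $|G_t|\le Ct^2$ on the sup-norm ball of radius $\kappa/4$ around $\ell_u$. So it is $Ct^2$-Lipschitz on the ball of radius $\kappa/8$.
\end{proof}

\subsection{Ellipticity}

\begin{prop}\label{prop:elliptic}
If $u\pm w\in K_\kappa$, then
\[
c|w|^2\le\sigma(u+w)+\sigma(u-w)-2\sigma(u)\le C|w|^2.
\]
Thus $\sigma$ is differentiable, and $\nabla\sigma$ is Lipschitz and strongly monotone on each $K_\kappa$.
\end{prop}

\begin{proof}[Proof of the upper bound]
Let $j:=\lceil L|w|\rceil$, $w':=w/j$ and $u'\in K_\kappa$. Apply Lemma~\ref{lem:add} on the torus of tilt $u'$, with $\zeta=\ell_{w'}$, $R=\lfloor L^{1/4}\rfloor$ and $A$ the sure event. As $\E\,\Xi\le C$, for large $L$ we get $Z_L(u'+w')Z_L(u'-w')\ge cZ_L(u')^2$. A second difference with step $w$ is a sum of $j^2$ second differences with step $w'$. Divide by $L^2$ and let $L\to\infty$.
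\end{proof}

For the hammock potential $U''$ vanishes, so the lower bound has to come from the hard core. To capture its contribution we approximate $U$. For small $\delta>0$ fix an even convex $U_\delta\in C^2(\R)$ which equals $U$ on $[-1+\delta,1-\delta]$, has bounded second derivative and satisfies $U_\delta'(1)\ge1/\delta$. Then $U_\delta(s)\ge|s|-1$. For fixed $L$ and $u$, the corresponding torus measure $\P_\delta$ converges to $\P$ in total variation as $\delta\to0$, and its partition function $Z_{L,\delta}(u)$ converges to $Z_L(u)$.

Let $k\ge3$ and $0<\lambda\le1/(2k+2)$. Near a vertex $x$ of the torus, write $\xi:=\ph+\ell_u$ for the tilted height. Call $x$ \emph{good} if
\begin{enumerate}
\item[(i)] no edge of $Q_{k+1}(x)$ is $\lambda$-extremal, and
\item[(ii)] $|\xi_z-\xi_x|\le\|z-x\|_1-3$ whenever $\|z-x\|_\infty=k+1$.
\end{enumerate}

\begin{lem}\label{lem:cycles}
There are $k$ and $\lambda$, depending only on $U$ and $\kappa$, such that the following holds for all $u\in K_\kappa$ and all large multiples $L$ of $k$. With $\P$-probability at least $1/2$ there are at least $L/(2k)$ disjoint cycles of good vertices with winding $(1,0)$.
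\end{lem}

\begin{proof}
If (ii) fails at $z$, then along a fixed shortest path from $x$ to $z$ the quantities $1-|\eta_e|$ sum to less than $3$. So at least $k/2$ of the first $k$ edges of the path are $6/k$-extremal.

Divide the torus into $k\times k$ blocks and call a block bad if it contains a vertex which is not good. A bad block has a witness nearby. The witness is either one $\lambda$-extremal edge, with at most $Ck^2$ choices, or a set of at least $k/2$ edges that are $6/k$-extremal, with at most $Ck^32^k$ choices. Among any $j$ blocks we can select $j/81$ which are far enough apart that their witnesses are disjoint. If all of these are bad, at least half have witnesses of the same type. Both $k^32^k(C/k)^{k/14}$ and $k^2(C\lambda)^{1/7}$ can be made arbitrarily small by choosing first $k$ and then $\lambda$. So by \eqref{eq:rare} we can ensure that any $j$ blocks are all bad with probability at most $2^{-10j}$.

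Cut the torus of blocks along a horizontal line to obtain a cylinder. Consider self-avoiding paths of blocks from its bottom to its top, with diagonal steps allowed. The probability that at least half the blocks of some such path are bad is at most $\sum_{j\ge L/k}(L/k)8^j2^j2^{-5j}\le1/2$. If there is no such path, then Menger's theorem and planar duality give $L/(2k)$ disjoint circuits around the cylinder consisting of blocks which are not bad.
\end{proof}

Fix these $k$ and $\lambda$. We write $Dg$ for the gradient of a function $g$ with respect to the heights.

\begin{lem}\label{lem:hardy}
For all small $\delta$, every edge $e$ incident to a vertex $x$, and every smooth function $g$ of $\nabla\ph$ with $g$ and $Dg$ bounded,
\[
\E_\delta\big[g^21_{\{x\text{ is good}\}}\big]\le C\,\E_\delta\big[|Dg|^2+U_\delta''(\eta_e)g^2\big].
\]
The constant does not depend on $\delta$ or $L$.
\end{lem}

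\begin{proof}
Condition on the heights outside $Q_k(x)$, and suppose that they have an extension $\xi$ for which $x$ is good. Let $\rho$ be the conditional law and put $\mathcal D:=\int(|Dg|^2+U_\delta''(\eta_e)g^2)\,d\rho$. It suffices to show that $\int g^2d\rho\le C\mathcal D$.

Write $e=(y,x)$ and let $j\in\{0,1\}$. Prescribe the value $\xi_y+j$ at $x$, and the values of $\xi$ at $y$ and at all $z$ with $\|z-x\|_\infty=k+1$. By (i), (ii) and $\lambda\le1/(2k+2)$, these data are $(1-\lambda)$-Lipschitz for the graph distance of $Q_{k+1}(x)$ with $e$ deleted. Extend them to a $(1-\lambda)$-Lipschitz function $\xi^j$ on that graph. Consider the tube of configurations
\[
(1-s)\xi^0+s\xi^1+a,\qquad0\le s\le1,\quad a\in[-\lambda/4,\lambda/4]^{Q_k(x)},\quad a_x=a_y.
\]
On the tube $\eta_e=s$, and all other gradients are at most $1-\lambda/2$ in absolute value. Together with $U_\delta(s)\ge|s|-1$, this shows that the normalizing constant of $\rho$ lies between $c$ and $C$. Hence $\rho$ has bounded variance, and on the tube its density is comparable to $e^{-U_\delta(s)}$.

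For a smooth function $h$ on $[0,1]$, integration by parts and $U_\delta'(0)=0$ give
\[
\int_0^1(h'^2+U_\delta''h^2)e^{-U_\delta}=\int_0^1(h'-U_\delta'h)^2e^{-U_\delta}+U_\delta'(1)h(1)^2e^{-U_\delta(1)}.
\]
Since $h(0)=h(1)e^{-U_\delta(1)}-\int_0^1(h'-U_\delta'h)e^{-U_\delta}$, the right side is at least $h(0)^2/2$. It follows that
\[
\max_{[0,1/2]}h^2\le C\int_0^1(h'^2+U_\delta''h^2)e^{-U_\delta}.
\]
Apply this to $g$ on each line of the tube. If $B$ is the half of the tube where $s\le1/2$, we obtain $\int_Bg^2d\rho\le C\mathcal D$. Also $\rho(B)\ge c$.

A log-concave probability measure satisfies the Poincar\'e inequality with a constant at most a universal multiple of the trace of its covariance \cite{KLS,Bob}. So $\var_\rho g\le C\mathcal D$. Finally, $\rho(B)(\int g\,d\rho)^2\le2\int_Bg^2d\rho+2\var_\rho g$, which completes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Proposition~\ref{prop:elliptic}]
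By symmetry assume $|w_1|=|w|$. Let $\Phi(s):=-\log Z_{L,\delta}(u+sw)$. With expectations taken at tilt $u+sw$,
\[
\Phi''(s)=\E_\delta\sum_eU_\delta''(\eta_e)w_e^2-\var_\delta F,\qquad F:=\sum_eU_\delta'(\eta_e)w_e.
\]
We use the variational form of the Helffer--Sj\"ostrand representation \cite{HS}. Let $\mathcal L$ be the operator on the Euclidean space of configurations modulo constants given by $\E_\delta[f\mathcal L\psi]=\E_\delta[Df\cdot D\psi]$. The functions $\mathcal L\psi$ with $\psi\in C_c^\infty$ are dense in the mean-zero subspace of $L^2(\P_\delta)$ \cite{CFM}. So $\var_\delta F=\sup_\psi\E_\delta[2F\mathcal L\psi-(\mathcal L\psi)^2]$. Put $V:=D\psi$, which is a function on the vertices. Bochner's formula reads
\[
\E_\delta(\mathcal L\psi)^2=\E_\delta\Big[\sum_x|DV_x|^2+\sum_eU_\delta''(\eta_e)(\nabla_eV)^2\Big].
\]
With $g_e:=w_e-\nabla_eV$ we obtain
\[
\Phi''(s)=\inf_\psi\E_\delta\Big[\sum_x|DV_x|^2+\sum_eU_\delta''(\eta_e)g_e^2\Big]\ge c\inf_\psi\E_\delta\sum_{e\text{ with a good endpoint}}g_e^2.
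\]
The inequality uses $\sum_e|Dg_e|^2\le8\sum_x|DV_x|^2$ and Lemma~\ref{lem:hardy}.

The sum of $g_e$ along a cycle with winding $(1,0)$ is $Lw_1$. So on the event of Lemma~\ref{lem:cycles}, the Cauchy--Schwarz inequality bounds the last sum from below by $cL^2|w|^2$. Hence $\liminf_{\delta\to0}\Phi''(s)\ge cL^2|w|^2$ for each $s\in[-1,1]$. Integrate against $1-|s|$, use Fatou's lemma and let $L\to\infty$.
\end{proof}

\section{Regularity of nearly planar surfaces}\label{sec:reg}

In this section $\tau$ is an admissible boundary condition on $\partial Q_r$, the function $\ph$ is sampled from $\mu_{Q_r}^\tau$, and $m:=\E\ph$. We have
\begin{equation}\label{eq:azuma}
\P\Big(\max_{Q_r}|\ph-m|\ge r^{3/4}\Big)\le Ce^{-c\sqrt r}.
\end{equation}
This follows from the martingale argument of Cohn, Elkies and Propp \cite{CEP}. Reveal the heights along a shortest path from the boundary to $x$. Each new height is confined to an interval of length $2$. By monotonicity it changes the conditional mean of $\ph_x$ by at most $2$, and Azuma's inequality applies.

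\subsection{The mean is an approximate solution}
Put $t:=\lceil r^{1/5}\rceil$ and $T:=\lceil r^{3/5}\rceil$. For a lattice function $f$, let $\bar f$ be its bilinear interpolation convolved with a fixed smooth even probability density, scaled to have support in $B_{T/2}$. On $\Z^2$, the function $\bar f$ is an average of translates of $f$ by vectors of $Q_T$. If $|\nabla f|\le b$, then $|\nabla\bar f|\le b$, the second derivatives of $\bar f$ are at most $Cb/T$, and $|\bar f-f|\le CbT$.

\begin{lem}\label{lem:sub}
Let $r\ge C$. Let $\zeta\in C^2(\R^2)$ have gradient in $K_\kappa$ and second derivatives bounded by $r^{-4/5}$. Let $\Lambda\subseteq Q_r$ be such that $m\le\zeta$ on $\partial\Lambda$, and define $v:=(m-\zeta-20T)_+$ on $\Lambda$ and $v:=0$ elsewhere. Then
\[
\int_{\R^2}\Big(c|\nabla\bar v|^2+\nabla\sigma(\nabla\zeta)\cdot\nabla\bar v\Big)\le Cr^{9/5}.
\]
\end{lem}

\begin{proof}
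As $m-\zeta$ changes by at most $2$ along an edge, $v$ vanishes within $\ell^\infty$-distance $5T$ of the complement of $\Lambda$. Replace $\zeta$ by $\zeta+20T$. Define the convex functional
\[
\Gamma(f):=t^{-2}\sum_{x:\;x+\Box_t\subseteq Q_r}G_t(f(x+\cdot)).
\]

Fix a class of $x$ modulo $t\Z^2$. The cells of this class tile a rectangle containing $Q_{r-t}$, and their rings have at most $Cr^2/t$ vertices in total. The marginal of $\ph$ on these rings has density proportional to $e^{-V}$. Here $V$ is the sum of $G_t$ over the cells, plus a convex function of the values on the boundary of the rectangle. By \eqref{eq:F}, $V(m)$ is finite and $V(m)\le V(m-v)+Cr^2/t$. The boundary terms cancel, since $v=0$ there. Averaging over the $t^2$ classes gives
\[
\Gamma(m)\le\Gamma(m-v)+Cr^2/t.
\]
On any cell where $v$ is not identically zero, $m-v=m\wedge\zeta$ and $\zeta+v=m\vee\zeta$. So submodularity gives $\Gamma(m-v)+\Gamma(\zeta+v)\le\Gamma(m)+\Gamma(\zeta)$. Hence $\Gamma(\zeta+v)\le\Gamma(\zeta)+Cr^2/t$, and by convexity
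\[
\Gamma(f)\le\Gamma(\zeta)+Cr^2/t\quad\text{for }f:=\zeta+v/2.
\]

The function $f$ satisfies $|\nabla f|\le1-\kappa/2$. By Jensen's inequality, with \eqref{eq:Gbound} used for the cells near $\partial Q_r$, we have $\Gamma(\bar f)\le\Gamma(f)+CrT$. On each cell, both $\bar f$ and $\zeta$ are within $Ct^2/T$ of their tangent planes. So \eqref{eq:affine} gives
\[
\int_{B_r}\sigma(\nabla\bar f)\le\int_{B_r}\sigma(\nabla\zeta)+Cr^{9/5}.
\]
Finally $\nabla\bar f=\nabla\zeta+\frac12\nabla\bar v+O(r^{-1/5})$. The lemma follows from the lower bound in Proposition~\ref{prop:elliptic}.
\end{proof}

Applying the lemma to $-\ph$ gives the corresponding statement for functions lying below $m$.

If $\zeta$ is affine, the linear term integrates to zero. Poincar\'e's inequality then gives $\int\bar v^2\le Cr^{19/5}$. As $\bar v$ has bounded gradient, $(\max\bar v)^4\le Cr^{19/5}$. We obtain an approximate maximum principle: for $u\in K_\kappa$ and $\Lambda\subseteq Q_r$,
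\begin{equation}\label{eq:maxp}
\max_\Lambda\pm(m-\ell_u)\le\max_{\partial\Lambda}\pm(m-\ell_u)+Cr^{19/20}.
\end{equation}

\subsection{Improvement of flatness}
Call a function \emph{$(u,\eps,r)$-flat} on a set if it is within $\eps r$ of $\ell_u$ plus a constant there. Set $\alpha:=1/25$.

We use the following consequence of the De Giorgi--Nash theorem \cite[Chapter 8]{GT}, applied to difference quotients. Let $w\in H^1(B_{0.7})$ be a bounded weak solution of $\operatorname{div}a(\nabla w)=0$, where $a$ is Lipschitz and strongly monotone on a convex set containing the values of $\nabla w$. Then
\begin{equation}\label{eq:DG}
\|w\|_{C^{1,\beta}(B_{0.6})}\le C\|w\|_{L^\infty(B_{0.7})},
\end{equation}
with $C$ and $\beta>0$ depending only on the Lipschitz and monotonicity constants of $a$.

\begin{lem}\label{lem:step}
There are $\theta\in(0,\frac1{20}]$, $\eps_*>0$ and $r_*$, depending only on $U$ and $\kappa$, such that the following holds. Let $r\ge r_*$, $r^{-\alpha}\le\eps\le\eps_*$ and $u\in K_\kappa$. Let $\tau$ be $(u,\eps,r)$-flat and put $r':=\lfloor\theta r\rfloor$. Then for each $x\in Q_{r/2}$ there is a slope $u'$ with $|u'-u|\le C\eps$ such that, with probability at least $1-1/r$, the function $\ph$ is $(u',\eps/2,r')$-flat on $Q_{r'+1}(x)$.
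\end{lem}

\begin{proof}
Consider any sequence of data $r_j\to\infty$, $r_j^{-\alpha}\le\eps_j\to0$, $u_j\in K_\kappa$ and $|\tau_j-\ell_{u_j}|\le\eps_jr_j$. Let $m_j$ be the means, and set
\[
w_j(z):=\frac{(\bar m_j-\ell_{u_j})(r_jz)}{\eps_jr_j}\quad(z\in B_{0.9}),\qquad a_j(p):=\frac{\nabla\sigma(u_j+\eps_jp)-\nabla\sigma(u_j)}{\eps_j}.
\]
By Proposition~\ref{prop:elliptic}, along a subsequence $a_j$ converges locally uniformly to a map $a:\R^2\to\R^2$. This map is Lipschitz and strongly monotone, with constants depending only on $U$ and $\kappa$. We claim that along a further subsequence $w_j$ converges uniformly on $B_{0.7}$ to a weak solution $w$ of $\operatorname{div}a(\nabla w)=0$ with $|w|\le1$.

\emph{Bounds.} Both $T$ and $r_j^{19/20}$ are $o(\eps_jr_j)$. So \eqref{eq:maxp} gives $|m_j-\ell_{u_j}|\le(1+o(1))\eps_jr_j$ on $Q_{r_j}$. Let $\chi$ be a fixed function with bounded and continuous first and second derivatives. Apply Lemma~\ref{lem:sub} to $\zeta:=\ell_{u_j}+\eps_jr_j\chi(\cdot/r_j)$ and a set $\Lambda$ on whose boundary $m_j\le\zeta$. With $v_j(z):=\bar v(r_jz)/(\eps_jr_j)$ the conclusion becomes
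\begin{equation}\label{eq:rescaled}
\int\Big(c|\nabla v_j|^2+a_j(\nabla\chi)\cdot\nabla v_j\Big)\le Cr_j^{-1/5}\eps_j^{-2}=o(1).
\end{equation}
In particular $v_j$ is bounded in $H^1$. Take $\Lambda=Q_{r_j}$, with $\chi=-2$ on $B_{0.9}$ and $\chi=2$ outside $B_{0.95}$. Then $v_j-w_j$ is constant on $B_{0.8}$, so $w_j$ is bounded in $H^1(B_{0.8})$.

\emph{Compactness.} Let $z\in B_{0.7}$ and let $\rho$ be small. By the Courant--Lebesgue lemma, there is a circle around $z$ with radius in $[\rho,\sqrt\rho]$ on which $w_j$ oscillates by at most $C/\sqrt{\log(1/\rho)}$. By \eqref{eq:maxp} the same bound, plus $o(1)$, holds inside the circle. Hence a subsequence converges uniformly on $B_{0.7}$ to a continuous $w\in H^1(B_{0.7})$ with $|w|\le1$.

\emph{The equation.} Let $\chi$ be smooth with $\chi>w$ on $\partial B_{0.7}$, and take $\Lambda=Q_{0.7r_j}$. Then $v_j$ converges to $(w-\chi)_+1_{B_{0.7}}$, uniformly and weakly in $H^1$. So \eqref{eq:rescaled} gives
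\begin{equation}\label{eq:minty}
\int_{B_{0.7}}a(\nabla\chi)\cdot\nabla(w-\chi)_+\le0.
\end{equation}
By approximation this extends to continuous $\chi\in H^1(B_{0.7})$ with $\chi>w$ on the boundary. Take $\chi=w-s\psi+\delta$, where $\psi\ge0$ is smooth with compact support in the interior of $B_{0.7}$. Let $\delta\downarrow0$, divide by $s$ and let $s\downarrow0$. We obtain $\int a(\nabla w)\cdot\nabla\psi\le0$. The argument for $-\ph$ gives the opposite inequality, and the claim follows.

\emph{Conclusion.} By \eqref{eq:DG} we may choose $\theta$, depending only on $U$ and $\kappa$, such that for all $z\in B_{1/2}$ any such $w$ is within $\theta/16$ of its tangent plane at $z$ on $z+B_{2\theta}$. Also $|\nabla w(z)|\le C$. Thus, for large $j$ in the subsequence and any $x\in Q_{r_j/2}$, the mean $m_j$ is within $\eps_j\theta r_j/8$ of an affine function with slope $u_j+\eps_j\nabla w(x/r_j)$ on $Q_{2\theta r_j}(x)$. By \eqref{eq:azuma}, the conclusion of the lemma holds for these $j$. Since the sequence was arbitrary, suitable $\eps_*$ and $r_*$ exist.
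\end{proof}

\begin{prop}\label{prop:flat}
There are $\bar\eps,\kappa'>0$ and $\bar r,\bar n$, depending only on $U$ and $\kappa$, such that the following holds. Let $u\in K_{2\kappa}$, $\eps\le\bar\eps$ and $n\ge\bar n$, and let $\ph$ be sampled from $\mu_{Q_n}^\tau$ with $\tau$ $(u,\eps,n)$-flat. Define $r_0:=n$, $r_{j+1}:=\lfloor\theta r_j\rfloor$ and $\eps_j:=\max\{2^{-j}\eps,r_j^{-\alpha}\}$. Let $x\in Q_{n/2}$.
\begin{enumerate}
\item If $j\ge1$ and $r_j\ge\bar r$, then with probability at least $1-1/r_j$ there is a slope $u'$ with $|u'-u|\le C(\eps+r_j^{-\alpha})$ such that $\ph$ is $(u',\eps_j,r_j)$-flat on $Q_{r_j+1}(x)$.
\item The vertex $x$ is $\kappa'$-loose.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:step} first in $Q_n$, and then in $Q_{r_1}(x),Q_{r_2}(x),\dots$, each time conditioning on the heights outside the box. The total change of slope is at most $C\sum_{i<j}\eps_i\le C(\eps+r_j^{-\alpha})$. If $\bar\eps$ is small and $\bar r$ is large, then all slopes stay in $K_\kappa$ and all $\eps_i$ are at most $\min\{\eps_*,\kappa/2\}$. The probability that some step fails is at most $\sum_{i<j}1/r_i\le1/r_j$. This proves (1).

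For (2), let $r$ be the last $r_j$ which is at least $\bar r$, so that $r\le C$. With probability at least $1/2$, the function $\ph$ is within $\kappa r/2$ on $\partial Q_r(x)$ of an affine function $\ell$ with slope in $K_\kappa$. Condition on such boundary values. Let $b_z:=\frac\kappa2(\|z-x\|_\infty-1)_+$ and
\[
\Psi(\ph)_z:=\tfrac12\ph_z+\tfrac12\operatorname{median}(\ell_z-b_z,\ \ph_z,\ \ell_z+b_z).
\]
This map fixes the boundary values and acts on each height by an increasing function with derivative at least $1/2$. Along an edge $e$ the median changes by at most $\max\{|\nabla_e\ph|,1-\kappa/2\}$. So $U(\nabla_e\Psi(\ph))\le U(\nabla_e\ph)+C$. The image of the set of Lipschitz configurations therefore has conditional probability at least $c^{r^2}$. On the edges incident to $x$ the median equals $\ell$, so there $|\nabla_e\Psi(\ph)|\le1-\kappa/2$.
\end{proof}

Combining part (2) with Corollary~\ref{cor:MW}, under the hypotheses of the proposition we have
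\begin{equation}\label{eq:deloc}
q_n(\tau)\le C(\log n)^{-1/3}.
\end{equation}

\section{Proof of the main theorems}\label{sec:proofs}

We first state what we use from \cite{She}. The specific free energy of a translation-invariant gradient measure $\nu$ is
\[
\sfe(\nu):=\lim_{t\to\infty}t^{-2}F_t(\nu),\qquad F_t(\nu):=\E_\nu\sum_{e\subset\Box_t}U(\nabla_e\ph)-\ent_\nu(\Box_t).
\]
Here $\ent_\nu(A)$ is the differential entropy of $(\ph_x-\ph_0)_{x\in A\setminus\{0\}}$. The value $\sfe(\nu)$ is the average of $\sfe$ over the ergodic components of $\nu$. The measure $\mu_u$ is the only ergodic measure minimizing $\sfe$ among translation-invariant measures of slope $u$ \cite[Chapters 2, 3 and 8]{She}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n_j\to\infty$ and $\eps_j\to0$, and let $\tau_j$ be admissible and $(u,\eps_j,n_j)$-flat on $\partial Q_{n_j}$. Let $\mu$ be a weak limit point of the gradient marginals of $\P_j:=\mu_{Q_{n_j}}^{\tau_j}$. It suffices to show that $\mu=\mu_u$. Indeed, $\mu_{Q_k}^\ph$ is continuous in total variation at Lipschitz $\ph$, so weak convergence to $\mu_u$ implies convergence in total variation on $Q_k$.

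\emph{The limit is Gibbs.} Let $Y\not\ni0$ be finite. By Proposition~\ref{prop:flat}(2) and \eqref{eq:loosen}, the vector $(\ph_y-\ph_0)_{y\in Y}$ has density at most $C^{|Y|}$ under $\P_j$ for large $j$, and hence under $\mu$. So $\mu$ is carried by Lipschitz functions. The continuity just mentioned shows that it is a gradient Gibbs measure.

\emph{The limit is translation invariant.} Let $n:=n_j-2$ and let $z$ be a unit lattice vector. Under $\P_j$, the restrictions of $\ph$ and $\ph(z+\cdot)$ to $\partial Q_n$ differ by less than $1$. The first is within $\eps_jn_j+4$ of an affine function with slope $u$. By Lemma~\ref{lem:sandwich} and \eqref{eq:deloc}, the distance between the gradient laws of $\ph$ and $\ph(z+\cdot)$ on any fixed box tends to zero.

\emph{The limit has slope $u$.} Given a large integer $\rho$, apply Proposition~\ref{prop:flat}(1) at $x=0$ and a scale between $\rho$ and $C\rho$, and let $j\to\infty$. We find
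\[
\mu\big(|\ph_{\rho z}-\ph_0-\rho\,u\cdot z|\le C\rho^{1-\alpha}\big)\ge1-1/\rho.
\]
By the ergodic theorem, almost every ergodic component of $\mu$ has slope $u$.

\emph{The limit minimizes the free energy.} Let $\hat G_t$ be defined as $G_t$, but with full weight on the edges of the ring. For a translation-invariant $\nu$ with slope $u$ and finite energy, the chain rule for entropy gives
\[
F_t(\nu)\ge\E_\nu\hat G_t(\ph)-\ent_\nu(\text{ring}),
\]
with equality when $\nu$ is Gibbs. By Jensen's inequality and \eqref{eq:affine}, the right side is at least $\hat G_t(\ell_u)-4t\log2=t^2\sigma(u)+O(t)$. So $\sfe(\nu)\ge\sigma(u)$.

Under $\P_j$ the heights on the ring have density proportional to $\exp(-\hat G_t-V)$ with $V$ convex. By \eqref{eq:F} for $\hat G_t+V$ and Jensen's inequality for $V$,
\[
\E_j\hat G_t(\ph)\le\hat G_t(\E_j\ph)+4t.
\]
As $\E_j(\ph_x-\ph_0)\to u\cdot x$, Fatou's lemma gives $\E_\mu\hat G_t(\ph)\le\hat G_t(\ell_u)+4t$. The density bound gives $\ent_\mu(\text{ring})\ge-Ct$. Hence $\sfe(\mu)=\sigma(u)$. Almost every ergodic component of $\mu$ is therefore a minimizer of slope $u$, and $\mu=\mu_u$.
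\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shape}]
Let $z$ be liquid, $u:=\nabla f(z)$ and $\eps>0$. For a small fixed $\rho$ and $r:=\lfloor\rho n\rfloor$, the function $\ph^n$ is $(u,\eps,r)$-flat on $\partial Q_r(x_n)$ with probability tending to one. Condition on these values and apply Theorem~\ref{thm:main}.

For openness, apply Proposition~\ref{prop:flat}(1) instead, and let $n\to\infty$ with $j$ fixed. For every $z'$ near $z$, we find that $f$ is within $2^{-j}\eps\theta^j\rho$ of an affine function on $z'+B_{\theta^j\rho}$, with slope within $C\eps$ of $u$. These slopes form a Cauchy sequence. So $f$ is differentiable at $z'$ and $|\nabla f(z')-u|\le C\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Under a translation-invariant measure on Lipschitz functions modulo constants, the ergodic theorem gives, almost surely, a slope $u\in(-1,1)^2$ with $\ph_x-\ph_0=u\cdot x+o(\|x\|_1)$. Together with Theorem~\ref{thm:dich} this shows that (b) implies (c).

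Together with \eqref{eq:deloc} it also shows that $\E q_n(\ph)\to0$ under $\mu_u$. A Gibbs measure projecting to $\mu_u$ would then give probability zero to $\{\ph_0\in I\}$ for every unit interval $I$, which is impossible. So (a) implies (b).

Assume (c). By \eqref{eq:azuma} and the Borel--Cantelli lemma, we may fix a function $\ph$ with $\ph_0=0$ having three properties. It satisfies the inequality in (c). It is within $r^{3/4}$ of the mean of $\mu_{Q_r}^\ph$ for all large $r$. And the gradient marginals of $\mu_{Q_r}^\ph$ converge to $\mu$. Along some sequence $n_j\to\infty$, the functions $\ph(n_j\,\cdot)/n_j$ converge locally uniformly to a function $f$ with $\nabla f\in K_\kappa$ almost everywhere.

Fix $R>0$. Let $\chi\in C^2(\R^2)$ have bounded second derivatives and gradient in $K_{\kappa/2}$, with $\chi>f$ on $\partial B_R$. Apply Lemma~\ref{lem:sub} with $r=\lfloor2Rn_j\rfloor$, $\Lambda=Q_{Rn_j}$ and $\zeta=n_j\chi(\cdot/n_j)$. In the limit,
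\[
\int_{B_R}\nabla\sigma(\nabla\chi)\cdot\nabla(f-\chi)_+\le0.
\]
Take for $\chi$ mollifications of $f-s\psi+\delta$ with $s$ small, and argue as after \eqref{eq:minty}. This shows that $\operatorname{div}\nabla\sigma(\nabla f)=0$ on $\R^2$. Applying \eqref{eq:DG} to $f(R\,\cdot)/R$ and letting $R\to\infty$ gives $f=\ell_u$ for some $u\in K_\kappa$. So $\ph$ is $(u,o(1),n_j)$-flat on $\partial Q_{n_j}$, and Theorem~\ref{thm:main} yields $\mu=\mu_u$.
\end{proof}

\section{A localized Gibbs measure}\label{sec:exotic}

In this section we prove Theorem~\ref{thm:exotic}. The construction perturbs the saddle $|x_1|-|x_2|$. In each quadrant the active Lipschitz constraints are the interlacing inequalities. This suggests using the GUE corners process, which appears in a similar way at the turning points of random tilings \cite{OR}.

Let $\lambda_1^n>\dots>\lambda_n^n$ be the eigenvalues of the $n\times n$ corner of an infinite GUE matrix whose entries have unit variance. Set $\psi(i,j):=\lambda_j^{i+j-1}$ for $i,j\ge1$. The interlacing inequalities are exactly
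\begin{equation}\label{eq:interlace}
\psi(i+1,j)>\psi(i,j)>\psi(i,j+1).
\end{equation}
We need two facts. First, given the eigenvalues of all corners of size at least $n$, those of the smaller corners are uniformly distributed subject to \eqref{eq:interlace}. This follows from Baryshnikov's theorem \cite{Bar}, since conjugation by $U(n)$ preserves the law of the matrix and the spectra of the larger corners. Second,
\[
M:=\sup_n\max\Big\{|\lambda_1^n-2\sqrt n|,\ |\lambda_n^n+2\sqrt n|,\ \max_{j<n}(\lambda_j^n-\lambda_{j+1}^n)\Big\}<\infty\quad\text{almost surely.}
\]
Indeed, by eigenvalue rigidity \cite{EYY}, outside events of summable probability each $\lambda_j^n/\sqrt n$ is within $n^{-0.6}$ of the corresponding quantile of the semicircle law. Consecutive quantiles differ by $O(n^{-2/3})$.

Divide $\Z^2$ into four quadrants by the lines $x_1=\frac12$ and $x_2=\frac12$. Attach to each quadrant $q$ an independent copy $(\psi^q,M^q)$ of $(\psi,M)$. For $\eps>0$ and $x$ in the quadrant $q$, define
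\[
\ph_x:=i-j-\eps\,\psi^q(i,j),\qquad i:=|x_1-\tfrac12|+\tfrac12,\quad j:=|x_2-\tfrac12|+\tfrac12.
\]
On an edge inside a quadrant the gradient is $\pm(1-\eps g)$, where $g\in(0,M^q]$ is one of the differences in \eqref{eq:interlace}. The Lipschitz condition on this edge says that $0<\eps g<2$. The endpoints of an edge between two quadrants have the same $(i,j)$, with $i=1$ or $j=1$. The gradient on such an edge is $\eps$ times a difference of two largest, or two smallest, eigenvalues of corners of the same size. So $\ph$ is Lipschitz whenever $2\eps\max_qM^q<1$, an event whose probability tends to one as $\eps\to0$.

Let $\rho$ be the law of $\ph$ conditioned to be Lipschitz, and let $\Lambda$ be finite. Before this conditioning, the law of $\ph|_\Lambda$ given the other heights is uniform subject to interlacing. The Lipschitz condition implies interlacing. So under $\rho$ the conditional law is uniform on all Lipschitz extensions, and $\rho$ is a Gibbs measure for the hammock potential.

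For the spin model let $S_x:=\exp(\mathrm i\gamma\ph_x)$, with $\ph$ sampled from $\rho$. In any allowed spin configuration, the four angle increments around a face sum to a multiple of $2\pi$ which is smaller in absolute value than $4\gamma\le2\pi$. They therefore sum to zero. Hence, for a box $\Lambda$, every allowed filling of the spins in $\Lambda$ lifts to a unique Lipschitz function which agrees with $\ph$ on the connected set $\Z^2\setminus\Lambda$. This bijection carries the uniform measure to the uniform measure, so the law of $S$ is a Gibbs measure. As $\eps\to0$, the height $\ph_0$ tends to zero in $\rho$-probability. So $\E S_0\ne0$ for small $\eps$.\qed

\section{Discussion and open questions}\label{sec:open}

For the potentials \eqref{eq:U}, delocalization, translation invariance and non-extremal macroscopic slope are equivalent properties of an extremal state, and all three can fail. Several questions remain.

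\textbf{Integer heights.} Theorem~\ref{thm:dich} covers integer-valued Lipschitz functions. An analog of Theorem~\ref{thm:main} at non-integer slopes would require delocalization for all nearly planar boundary conditions, and a replacement for Proposition~\ref{prop:elliptic}. Our proofs of both use the continuity of the heights.

\textbf{Higher dimensions.} We expect Theorem~\ref{thm:main} to hold on $\Z^d$ for $d\ge3$. There $q_n$ should not tend to zero, so Lemma~\ref{lem:sandwich} would have to be replaced, perhaps by a Harnack inequality for the difference of two surfaces.

\textbf{The localized states.} The measure of Section~\ref{sec:exotic} satisfies $\ph_x=|x_1|-|x_2|+O(\|x\|_1^{1/2})$. Which asymptotic shapes can a Gibbs measure have? Does every potential satisfying \eqref{eq:U} have a Gibbs measure?

\textbf{Rates and singular points.} Our proof gives no rate in Theorem~\ref{thm:main}. We expect that $\delta$ can be taken to be $C(\eps+n^{-c})$ for fixed $k$ and $u$. It would also be interesting to know whether every interior point of a limit shape is liquid when the boundary data have an extension with Lipschitz constant smaller than one.

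\end{document}
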